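\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[top=2.7cm,bottom=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{paralist}
\usepackage{hyperref}

\newtheorem{propoIntro}{Proposition}
\newtheorem{propo}{Proposition}[section]
\newtheorem{lemma}[propo]{Lemma}
\theoremstyle{definition}
\newtheorem{de}{Definition}[section]
\newtheorem{open}{Open question}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\herm}[2]{\langle #1,#2\rangle}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\tr}{tr}

\title[Singularities of the intrinsic biharmonic map flow on surfaces]
{Finite-time singularities of the intrinsic biharmonic map flow on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

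\begin{document}

\begin{abstract}
We show that the gradient flow of the intrinsic bienergy of maps from a closed surface can become singular in finite time, although the critical dimension of this energy is four.
If the target is a two-dimensional sphere with an arbitrary metric, every smooth map can be modified in an arbitrarily small disk, within its homotopy class, so that the flow blows up as early as we wish; the blow-up is stable under small perturbations in \(W^{2,2}\).
We deduce that the flow between two closed surfaces is globally smooth for all initial data if and only if the fundamental group of the target is infinite.
The results also hold for the sesquiharmonic map flow, and they give singular solutions in every dimension \(m\ge 2\).
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Intrinsic biharmonic maps between Riemannian manifolds are the critical points of the squared \(L^2\) norm of the tension field.
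They generalize \emph{harmonic maps} \cite{es,el,jiang} without any reference to an embedding of the target, and they have been studied through their \emph{gradient flow} \cite{lamm05,moser,wang} and together with the \emph{sesquiharmonic maps}, which interpolate between both notions \cite{branding,hm}.

Given closed Riemannian manifolds \(M\) and \(N\), the Dirichlet energy and the \emph{bienergy} of a smooth map \(u\colon M\to N\) are
\[
 E_1(u)=\frac12\int_M\abs{du}^2
 \qquad\text{and}\qquad
 E_2(u)=\frac12\int_M\abs{\tau(u)}^2,
\]
where \(\tau(u)=\tr\nabla du\) is the tension field.
For every \(\lambda\in\R\), the gradient flow of \(E_2+\lambda E_1\) is the fourth-order parabolic system
\begin{equation}\label{flow}
 \partial_t u=-L_u\tau(u)+\lambda\,\tau(u),
 \qquad\text{where}\quad
 L_u s=\tr\nabla^2 s+\tr R^N(s,du)\,du .
\end{equation}
This is the \emph{intrinsic biharmonic map heat flow} when \(\lambda=0\) and the \emph{sesquiharmonic map flow} when \(\lambda>0\).
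We write \(T(v)\in(0,+\infty]\) for the lifespan of the smooth solution that starts from \(v\in C^\infty(M,N)\).

The bienergy is invariant under dilations in dimension four, so that the flow is \emph{subcritical} when \(\dim M\le 3\).
In these dimensions the flow of the extrinsic energy \(\int_M\abs{\Delta u}^2\) is smooth for all times, whatever the target \cite{lamm04}; its known singularities occur in higher dimension \cite{cooper,ly}.
For the intrinsic flow, T.~Lamm has proved global smoothness when \(\dim M\le4\) and \(N\) is \emph{nonpositively curved} \cite{lamm05}.
Without a curvature assumption, the bienergy does not control the second derivatives of the map, since it vanishes on harmonic spheres of any size.
R.~Moser has described the bubbles that would appear at a singular time in dimension four \cite{moser}.
When \(M\) is a surface, A.~Harandi and R.~Moser have recently constructed global weak solutions of the sesquiharmonic map flow that are smooth outside finitely many points, at each of which a harmonic sphere separates \cite{hm}.
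These works do not tell \emph{whether a singularity can actually occur in a subcritical dimension}, and we know of no example in the literature.

\bigbreak

We answer this question, and we determine completely the surfaces between which the flow is globally smooth (proposition~\ref{dichotomy}).

\begin{propoIntro}\label{introDichotomy}
Let \(M\) and \(N\) be closed connected Riemannian surfaces and let \(\lambda\in\R\).
Then \(T(v)=+\infty\) for every \(v\in C^\infty(M,N)\) if and only if \(\pi_1(N)\) is infinite.
\end{propoIntro}

The substance of this statement is the existence of singular solutions.
They turn out to be \emph{stable} and to be present in \emph{every homotopy class}, for arbitrary metrics on \(M\) and \(N\) (proposition~\ref{blowup}).

\begin{propoIntro}\label{introBlowup}
Let \(M\) be a closed Riemannian surface, let \(N\) be a Riemannian surface diffeomorphic to \(\mathbb S^2\) or to \(\R P^2\) and let \(\lambda\in\R\).
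For every \(v_0\in C^\infty(M,N)\) and every \(\varepsilon>0\), there is a smooth map \(v\) homotopic to \(v_0\) such that
\begin{enumerate}[(i)]
\item \(v=v_0\) outside a disk of radius \(\varepsilon\) and \(E_2(v)\le E_2(v_0)+\varepsilon\),
\item \(T(w)<\varepsilon\) for every smooth map \(w\) in a neighborhood of \(v\) in \(W^{2,2}(M,N)\).
\end{enumerate}
\end{propoIntro}

Taking \(v_0\) constant, we see that arbitrarily small bienergy does not prevent blow-up.
Through products and totally geodesic immersions, we also obtain singular solutions in every dimension \(m\ge2\), with values for instance in any sphere \(\mathbb S^n\), \(n\ge 2\), or any complex projective space (proposition~\ref{allDimensions}).

For the second-order harmonic map flow, for which dimension two is critical \cite{struwe}, singular solutions have been obtained by equivariant barriers \cite{cdy} and by gluing \cite{ddw}.
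We use neither a symmetry nor an approximate solution.
As in the topological blow-up arguments based on no-neck theorems \cite{qt,ly}, we show that a solution that lives too long would produce a sequence of almost critical maps that cannot exist.
The obstruction is here analytic and local.

\bigbreak

To describe it, we decompose the derivative of a map \(u\) from a disk to an oriented surface into its complex linear part \(\alpha_u\) and its complex antilinear part \(\beta_u\).
The main step is the following property of \emph{almost biharmonic maps} (proposition~\ref{obstruction}).

\begin{propoIntro}\label{introObstruction}
Let \((u_j)_{j\in\mathbb N}\) be a sequence of smooth maps from a disk to a Riemannian two-dimensional sphere such that \(\tau(u_j)\) and \(L_{u_j}\tau(u_j)\) are bounded in \(L^2\).
If the sequence converges to a smooth map \(u\) while a single antiholomorphic sphere of degree \(-1\) separates at the origin, then \(\alpha_u(0)=0\).
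\end{propoIntro}

The closest earlier results are the \emph{repulsion estimates} of P.~Topping for almost harmonic maps between round spheres \cite{topping}, extended by M.~Rupflin \cite{rupflin} and A.~Waldron \cite{waldron}.
They show that an antiholomorphic bubble attached at a regular point of a holomorphic map must be exponentially small in terms of the tension field.
Such bubbles do exist along sequences whose tension field tends to \(0\) in \(L^2\) (lemma~\ref{insertion}), so that the bound on \(L_{u_j}\tau(u_j)\) is essential.

Our proof starts from Topping's observation that the bubble forces the tension field to be large.
After normalization, the tension field converges to a nontrivial Jacobi field along the bubble.
At the next order, the linearized equation has no solution with the required decay (proposition~\ref{liouville}).
The bubble is connected to the rest of the map by weighted estimates, which are proved by a rescaling argument familiar from gluing theory (see for example \cite{pr}).

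\numberwithin{equation}{section}

\section{Energy estimates and lifespan of solutions}

\subsection{Definition of the flow and energy estimates}

All manifolds and metrics are smooth.
We embed \(N\) isometrically in a Euclidean space and we denote by \(\nabla\) the connection on \(u^*TN\) induced by the Levi-Civita connection.
Our curvature convention is \(R^N(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}\).
The operator \(L_u\) is symmetric and it is the linearization of the tension field: for every smooth family of maps,
\begin{equation}\label{linearization}
 \nabla_t\,\tau(u)=L_u\,\partial_t u .
\end{equation}

Writing \(\tau(u)=\Delta u+A(u)[du,du]\) with the second fundamental form of the embedding, the system \eqref{flow} becomes
\begin{equation}\label{extrinsic}
 \partial_t u+\Delta^2u=F(u),
\end{equation}
where \(F(u)\) is a finite sum of terms \(a(x,u)[D^{k_1}u,\dotsc,D^{k_\ell}u]\) with \(a\) smooth, \(1\le k_i\le3\) and \(k_1+\dotsb+k_\ell\le4\).
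This system is semilinear and parabolic.
For every \(v\in C^\infty(M,N)\), it has a unique maximal solution \(u\in C^\infty(M\times[0,T(v)),N)\) with \(u(0)=v\) \cite{lamm05,hm,mm}.

\begin{lemma}\label{energy}
For every \(K>0\), there is a constant \(C\) depending only on \(K\) such that if \(\abs\lambda\le K\), \(0\le t\le K\) and \(t<T(v)\), then
\[
 E_2(u(t))+\abs{E_1(u(t))-E_1(v)}
 +\int_0^t\!\!\int_M\bigl(\abs{L_u\tau(u)}^2+\abs{\partial_tu}^2\bigr)\le C\,E_2(v).
\]
\end{lemma}

\begin{proof}
By \eqref{linearization} and \eqref{flow},
\[
 \frac{d}{dt}E_2(u)=\int_M L_u\tau(u)\cdot\partial_tu
 \le-\frac12\int_M\abs{L_u\tau(u)}^2+\lambda^2E_2(u).
\]
Gr\"onwall's inequality bounds \(E_2(u(t))\) and the integral of \(\abs{L_u\tau(u)}^2\).
The equation then bounds the integral of \(\abs{\partial_tu}^2\).
The remaining term is bounded through the identity \(\frac{d}{dt}E_1(u)=-\int_M\tau(u)\cdot\partial_tu\).
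\end{proof}

\subsection{Concentration of energy at a singular time}

We denote by \(\D_r(a)\subset\C\) the disk of radius \(r\) centered at \(a\), and we set \(\D_r=\D_r(0)\).
We rely on two classical facts.

First, there are \(\varepsilon_0>0\) and \(C>0\) depending on \(N\) such that every \(u\in C^\infty(\D_1,N)\) with \(\int_{\D_1}\abs{Du}^2\le\varepsilon_0\) satisfies
\begin{equation}\label{smallEnergy}
 \norm{Du}_{W^{1,2}(\D_{1/2})}\le C\bigl(\norm{Du}_{L^2(\D_1)}+\norm{\tau(u)}_{L^2(\D_1)}\bigr)
\end{equation}
\cite{su,dt}.
Second, a harmonic map from \(\C\) to \(N\) with finite energy extends smoothly to the Riemann sphere \(\widehat\C\) \cite{su}.

For the sesquiharmonic map flow, the next criterion is due to Harandi and Moser \cite[theorems 1 and 3]{hm}.
We give a proof that covers every \(\lambda\).

\begin{propo}\label{continuation}
Let \(M\) be a closed surface and let \(N\) be a closed manifold.
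If \(T(v)<+\infty\), then \(du\) is unbounded on \(M\times[0,T(v))\) and there is a nonconstant harmonic map from \(\widehat\C\) to \(N\).
\end{propo}

\begin{proof}
By lemma~\ref{energy}, \(E_1(u(t))\) and \(E_2(u(t))\) are bounded on \([0,T(v))\).

We first assume that there is \(r>0\) such that \(\int_{B_r(x)}\abs{du(t)}^2\le\varepsilon_0\) for every \(x\) and every \(t\).
By \eqref{smallEnergy}, \(u(t)\) is bounded in \(W^{2,2}\), and thus \(du(t)\) is bounded in \(L^q\) for every \(q<+\infty\).
For \(k\ge1\), by \eqref{extrinsic},
\begin{equation}\label{higherEnergy}
 \frac{d}{dt}\int_M\abs{\Delta^ku}^2
 \le-\int_M\abs{\Delta^{k+1}u}^2+\int_M\abs{\Delta^{k-1}F(u)}^2 .
\end{equation}
Each term of \(\Delta^{k-1}F(u)\) is controlled by a product of at most \(2k+2\) factors \(\abs{D^{k_i}u}\) with \(k_i\ge 1\) and \(\sum_i(k_i-1)\le2k\).
We set \(\vartheta_i=\frac{k_i-1}{2k+1}\) and \(\frac1{p_i}=\frac{\vartheta_i}2+\frac{1-\vartheta_i}q\).
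The Gagliardo--Nirenberg inequality \cite{nirenberg} gives
\[
 \norm{D^{k_i}u}_{L^{p_i}}\le C\norm{du}_{W^{2k+1,2}}^{\vartheta_i}\norm{du}_{L^q}^{1-\vartheta_i},
\]
and \(\sum_i\frac1{p_i}\le\frac12\) when \(q\) is large.
Hence
\[
 \norm{\Delta^{k-1}F(u)}_{L^2}\le C\bigl(1+\norm{\Delta^{k+1}u}_{L^2}\bigr)^{\frac{2k}{2k+1}},
\]
and the right-hand side of \eqref{higherEnergy} is bounded from above.
All the derivatives of \(u\) are therefore bounded and the solution extends beyond \(T(v)\), which is a contradiction.

It follows that \(du\) is unbounded, and that there are times \(t_j\), points \(x_j\) and radii \(r_j\to0\) such that
\[
 \int_{B_{r_j}(x_j)}\abs{du(t_j)}^2=\max_{x\in M}\int_{B_{r_j}(x)}\abs{du(t_j)}^2=\varepsilon_0 .
\]
We dilate \(u(t_j)\) by the factor \(1/r_j\) in conformal charts centered at \(x_j\).
The tension fields of the new maps tend to \(0\) in \(L^2\), and these maps are bounded in \(W^{2,2}_\loc(\C)\) by \eqref{smallEnergy}.
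A subsequence converges in \(W^{1,2}_\loc(\C)\) to a nonconstant harmonic map with finite energy, which extends to \(\widehat\C\).
\end{proof}

\section{Sequences of almost biharmonic maps into a sphere}

Throughout this section, \(N\) is an oriented two-dimensional sphere with an arbitrary metric, of area \(\abs N\) and Gauss curvature \(\kappa\).

\subsection{Geometric preliminaries}

The rotation by a right angle makes \(TN\) a complex line bundle with a parallel Hermitian product \(\herm\cdot\cdot\), which we take complex linear in its first argument.
The curvature operator \(R^N(X,Y)\) is the multiplication by the imaginary number \(\frac\kappa2(\herm XY-\herm YX)\).

Let \(u\) be a smooth map from a planar domain, with coordinate \(z=x+iy\) and metric \(\rho\abs{dz}^2\), to \(N\).
We set
\begin{align*}
 \alpha_u&=\tfrac12(\partial_xu-i\,\partial_yu),&
 \beta_u&=\tfrac12(\partial_xu+i\,\partial_yu),\\
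 \nabla_z&=\tfrac12(\nabla_x-i\nabla_y),&
 \nabla_{\bar z}&=\tfrac12(\nabla_x+i\nabla_y).
\end{align*}
With respect to the Lebesgue measure, \(\abs{\alpha_u}^2+\abs{\beta_u}^2\) is the energy density and \(\abs{\alpha_u}^2-\abs{\beta_u}^2\) is the Jacobian.
Since the Levi-Civita connection is metric and has no torsion,
\begin{gather}
 \partial_{\bar z}\herm{s_1}{s_2}=\herm{\nabla_{\bar z}s_1}{s_2}+\herm{s_1}{\nabla_zs_2},\label{leibniz}\\
 \nabla_{\bar z}\alpha_u=\nabla_z\beta_u=\tfrac\rho4\,\tau(u).\label{firstOrder}
\end{gather}
We differentiate \eqref{firstOrder} along a family of maps with \(\partial_tu=s\).
Since \(\nabla_t\alpha_u=\nabla_zs\), we obtain from \eqref{linearization}
\begin{equation}\label{jacobi}
\begin{split}
 \tfrac\rho4\,L_us
 &=\nabla_{\bar z}\nabla_zs+\tfrac12\bigl(R^N(s,\partial_xu)+iR^N(s,\partial_yu)\bigr)\alpha_u\\
 &=\nabla_{\bar z}\nabla_zs+\tfrac{\kappa(u)}2\bigl(\herm s{\alpha_u}-\herm{\beta_u}s\bigr)\alpha_u .
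\end{split}
\end{equation}

Let \(U\colon\widehat\C\to N\) be an antiholomorphic diffeomorphism.
We write \(\zeta\) for the variable of \(U\), and we set \(b=\beta_U\) and \(e=\abs b^2\).
The section \(b\) does not vanish on \(\C\), and \(\nabla_\zeta b=0\) by \eqref{firstOrder}.
The metric \(e\abs{d\zeta}^2\) is the pull-back of the metric of \(N\).
Therefore
\begin{equation}\label{gauss}
 \partial_{\bar\zeta}\partial_\zeta\log e=-\tfrac12\kappa(U)\,e
 \qquad\text{and}\qquad
 e(\zeta)=\abs\zeta^{-4}\,\tilde e(1/\zeta),
\end{equation}
where \(\tilde e\) is smooth and positive near \(0\).

\subsection{Concentration of an antiholomorphic sphere}

\begin{de}\label{defConcentrate}
A sequence \((u_j)_{j\in\mathbb N}\) in \(C^\infty(\D_2,N)\) \emph{concentrates an antiholomorphic sphere on} \(u\in C^\infty(\D_2,N)\) whenever \(u_j\to u\) in \(L^2(\D_2)\) and, for every \(\chi\in C_c(\D_2)\),
\[
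 \int_{\D_2}\chi\abs{\alpha_{u_j}}^2\to\int_{\D_2}\chi\abs{\alpha_u}^2
 \qquad\text{and}\qquad
 \int_{\D_2}\chi\abs{\beta_{u_j}}^2\to\int_{\D_2}\chi\abs{\beta_u}^2+\abs N\,\chi(0).
\]
It \emph{concentrates a holomorphic sphere} whenever the same holds with \(\alpha\) and \(\beta\) exchanged.
\end{de}

The rest of this section is devoted to the following statement.

\begin{propo}\label{obstruction}
Let \((\rho_j)_{j\in\mathbb N}\) be smooth functions on \(\D_2\) that converge uniformly to a bounded function \(\rho\) with \(\inf\rho>0\).
Let \((u_j)_{j\in\mathbb N}\) concentrate an antiholomorphic sphere on \(u\).
If, for the metrics \(\rho_j\abs{dz}^2\),
\[
 \sup_{j\in\mathbb N}\int_{\D_2}\bigl(\abs{\tau(u_j)}^2+\abs{L_{u_j}\tau(u_j)}^2\bigr)<+\infty,
\]
then \(\alpha_u(0)=0\).
\end{propo}

We begin with an interior estimate.

\begin{lemma}\label{interior}
For every \(K\ge1\), there is \(C>0\) with the following property.
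Let \(\D_1\) carry a metric \(\rho\abs{dz}^2\) with \(1/K\le\rho\le K\), let \(u\in C^\infty(\D_1,N)\) and let \(\tau=\tau(u)\).
If \(\norm{Du}_{L^4}+\norm\tau_{L^2}+\norm{L_u\tau}_{L^2}\le K\), then \(\norm u_{C^{1,1/2}(\D_{1/2})}\le C\) and
\[
 \norm\tau_{L^\infty(\D_{1/2})}+\norm{\nabla\tau}_{L^2(\D_{1/2})}
 \le C\bigl(\norm\tau_{L^2(\D_1)}+\norm{L_u\tau}_{L^2(\D_1)}\bigr).
\]
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{roughLaplacian}
 \abs{(\nabla_x^2+\nabla_y^2)\tau}\le C\bigl(\abs{L_u\tau}+\abs{Du}^2\abs\tau\bigr).
\end{equation}
Let \(\chi\in C_c^\infty(\D_1)\) be equal to \(1\) on \(\D_{7/8}\).
An integration by parts gives
\[
 \norm{\nabla(\chi\tau)}_{L^2}^2\le C\bigl(\norm\tau_{L^2}^2+\norm{L_u\tau}_{L^2}^2+\norm{Du}_{L^4}^2\norm{\chi\tau}_{L^4}^2\bigr).
\]
Since \(\abs{D\abs{\chi\tau}}\le\abs{\nabla(\chi\tau)}\), Ladyzhenskaya's inequality yields
\[
 \norm{\chi\tau}_{L^4}^2\le C\norm{\chi\tau}_{L^2}\norm{\nabla(\chi\tau)}_{L^2}.
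\]
The estimate on \(\nabla\tau\) follows, and \(\tau\) is bounded in \(L^4(\D_{7/8})\).

The equation \(\Delta u=\rho\tau-A(u)[Du,Du]\) bounds \(u\) first in \(W^{2,2}_\loc(\D_1)\), and then in \(W^{2,4}(\D_{3/4})\subset C^{1,1/2}(\D_{3/4})\).
By \eqref{roughLaplacian} and Kato's inequality, \(\Delta\abs\tau\ge-C(\abs\tau+\abs{L_u\tau})\) in \(\D_{3/4}\).
The local boundedness of subsolutions \cite[theorem 8.17]{gt} gives the last estimate.
\end{proof}

If \(0<r\le1\), the map \(u(a+r\,\cdot)\), with the conformal factor \(\rho(a+r\,\cdot)\), has tension field \(r^2\tau\), and \(L_u\tau\) is replaced by \(r^4L_u\tau\).
The \(L^2\) norms of these sections are multiplied by at most \(r\) and \(r^3\).
The \(L^2\) bounds required in lemma~\ref{interior} are thus preserved by such dilations.

From now on, \((u_j)_{j\in\mathbb N}\) satisfies the assumptions of proposition~\ref{obstruction}.
We write \(\alpha_j\), \(\beta_j\), \(\tau_j\) and \(L_j\) for the objects associated with \(u_j\), and \(C\) for constants that do not depend on \(j\).

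\begin{lemma}\label{structure}
After extracting a subsequence and translating \(u_j\) and \(\rho_j\) by vectors that tend to \(0\), there are positive numbers \(\delta_j\to0\) and an antiholomorphic diffeomorphism \(U\colon\widehat\C\to N\) such that
\begin{enumerate}[(i)]
\item\label{outer} on every compact subset of \(\D_2\setminus\{0\}\), \(u_j\to u\) in \(C^1\), \(\tau_j\) is bounded in \(L^\infty\) and \(\nabla\tau_j\) is bounded in \(L^2\),
\item\label{inner} \(u_j(\delta_j\,\cdot)\to U\) in \(C^1_\loc(\C)\),
\item\label{neck} if \(r_j\to0\) and \(r_j/\delta_j\to+\infty\), then \(r_jDu_j(r_j\,\cdot)\to0\) locally uniformly in \(\C\setminus\{0\}\),
\item\label{pointwise} with \(\omega_j(z)=\delta_j+\abs z\), we have \(\omega_j\abs{Du_j}\le C\) in \(\D_{3/2}\) and
\[
 \lim_{r\to0}\,\limsup_{j\to\infty}\,\sup_{\D_r}\omega_j\abs{\alpha_j}=0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
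The limit of the energy densities has no atom outside the origin, so that \eqref{outer} follows from \eqref{smallEnergy} and lemma~\ref{interior}.

Since there is an atom at the origin, \(\delta_j^{-1}=\max_{\overline\D_1}\abs{Du_j}\) tends to \(+\infty\), and this maximum is achieved at points that tend to \(0\).
We translate these points to the origin.
By lemma~\ref{interior}, a subsequence of \(u_j(\delta_j\,\cdot)\) converges in \(C^1_\loc(\C)\) to a nonconstant map \(U\).
By definition~\ref{defConcentrate}, \(\alpha_U=0\) and \(\int_\C\abs{\beta_U}^2\le\abs N\).
Hence \(U\) extends to an antiholomorphic map on \(\widehat\C\), whose energy is \(\abs N\) times the absolute value of its degree.
It follows that \(U\) is a diffeomorphism and that \(\int_\C\abs{\beta_U}^2=\abs N\).
This proves \eqref{inner}.

The map \(U\) accounts for the whole atom, and therefore
\[
 \lim_{R\to\infty}\limsup_{j\to\infty}\int_{\D_{1/R}\setminus\D_{R\delta_j}}\abs{Du_j}^2=0 .
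\]
In the situation of \eqref{neck}, the derivatives of the maps \(u_j(r_j\,\cdot)\) thus tend to \(0\) in \(L^2_\loc(\C\setminus\{0\})\).
They tend to \(0\) locally uniformly by \eqref{smallEnergy} and lemma~\ref{interior}.

Finally, every sequence of points \(z_j\in\D_{3/2}\) has a subsequence along which either \(z_j\) stays away from \(0\), or \(z_j/\delta_j\) is bounded, or \(z_j\to0\) and \(\abs{z_j}/\delta_j\to+\infty\).
By \eqref{outer}, \eqref{inner} and \eqref{neck} respectively, \(\omega_j(z_j)\abs{Du_j(z_j)}\) is bounded in each case.
In the last two cases, \(\omega_j(z_j)\abs{\alpha_j(z_j)}\to0\), because \(\alpha_U=0\).
This proves \eqref{pointwise}.
\end{proof}

\subsection{Weighted estimates for the Cauchy--Riemann operators}

For a section \(s\) of \(u_j^*TN\), a point \(z\in\overline\D_1\) and \(\nu\in\R\), we define
\[
 [s](z)=\biggl(\frac{16}{\pi\,\omega_j(z)^2}\int_{\D_{\omega_j(z)/4}(z)}\abs s^2\biggr)^{1/2}
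 \qquad\text{and}\qquad
 \norm s_\nu=\sup_{z\in\overline\D_1}\frac{[s](z)}{\omega_j(z)^\nu}.
\]
The weight \(\omega_j\) is comparable to \(\omega_j(z)\) on the disk \(\D_{\omega_j(z)/4}(z)\), and this disk is contained in \(\D_{4/3}\) when \(j\) is large.
We set \(\mathcal A=\D_{4/3}\setminus\D_{1/2}\).

\begin{lemma}\label{weighted}
Let \(\nu\in\R\setminus\mathbb Z\).
There is \(C>0\) such that for every large \(j\) and every smooth section \(s\) of \(u_j^*TN\) over \(\D_{3/2}\),
\begin{equation}\label{estimateZ}
 \norm s_\nu\le C\bigl(\norm{\nabla_zs}_{\nu-1}+\norm s_{L^2(\mathcal A)}+\delta_j^{-\nu-1}\norm s_{L^2(\D_{\delta_j})}\bigr),
\end{equation}
and, if moreover \(\nu<2\),
\begin{equation}\label{estimateZbar}
 \norm s_\nu\le C\bigl(\norm{\nabla_{\bar z}s}_{\nu-1}+\norm s_{L^2(\mathcal A)}\bigr).
\end{equation}
\end{lemma}

The second estimate needs no term on the bubble, because the bundle \(U^*TN\) has negative degree.

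We use two local properties of the operators \(\nabla_z\) and \(\nabla_{\bar z}\).
In a complex chart of \(N\), they differ from \(\partial_z\) and \(\partial_{\bar z}\) by a coefficient that depends continuously on the map and its first derivative.
First, along maps that converge in \(C^1_\loc\), a sequence of sections \(s_j\) such that \(s_j\) and one of \(\nabla_zs_j\), \(\nabla_{\bar z}s_j\) are bounded in \(L^2_\loc\) is bounded in \(W^{1,2}_\loc\).
It has therefore a subsequence that converges strongly in \(L^2_\loc\) and weakly in \(W^{1,2}_\loc\).
Second, along a smooth map, a solution of \(\nabla_{\bar z}s=0\) is locally the product of a holomorphic function and a nonvanishing section, and thus has the unique continuation property.
The same holds for \(\nabla_z\), with antiholomorphic functions.

\begin{proof}[Proof of lemma~\ref{weighted}]
If one of the estimates fails, there are, along a subsequence, sections \(s_j\) with \(\norm{s_j}_\nu=1\) for which the corresponding terms in parentheses tend to \(0\).
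We choose \(z_j\in\overline\D_1\) such that \([s_j](z_j)\ge r_j^\nu/2\), where \(r_j=\omega_j(z_j)\).
Since \(s_j\to0\) in \(L^2(\mathcal A)\), we have \(\abs{z_j}\le3/4\) for large \(j\).
Up to a subsequence, one of three cases occurs.

If \(r_j\) has a positive limit, then \(s_j\) converges in \(L^2_\loc(\D_1\setminus\{0\})\) to a nontrivial solution of the homogeneous equation along \(u\).
This solution vanishes for \(\abs z>1/2\), which contradicts unique continuation.

If \(r_j\to0\) and \(r_j/\delta_j\to+\infty\), then by lemma~\ref{structure}~\eqref{neck} we may assume that \(u_j(r_j\,\cdot)\) converges to a constant in \(C^1_\loc(\C\setminus\{0\})\).
The sections \(r_j^{-\nu}s_j(r_j\,\cdot)\) converge to a nontrivial holomorphic or antiholomorphic function \(s\) on \(\C\setminus\{0\}\), and \(\abs{s(\zeta)}\le C\abs\zeta^\nu\) by the mean value property.
Since \(\nu\) is not an integer, all the Laurent coefficients of \(s\) vanish, which is a contradiction.

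If \(r_j/\delta_j\) is bounded, the sections \(\delta_j^{-\nu}s_j(\delta_j\,\cdot)\) converge in \(L^2_\loc(\C)\) to a nontrivial solution \(s\) of the homogeneous equation along \(U\).
The quadratic mean of \(s\) on \(\D_R\setminus\D_{R/2}\) is \(O(R^\nu)\) as \(R\to\infty\).
For \eqref{estimateZ}, the section \(s\) vanishes on \(\D_1\), and thus everywhere.
For \eqref{estimateZbar}, the function \(\herm sb\) is entire by \eqref{leibniz}, and it is \(O(\abs\zeta^{\nu-2})\) by \eqref{gauss}.
It vanishes since \(\nu<2\), and thus \(s=0\).
In both cases we have reached a contradiction.
\end{proof}

\subsection{Jacobi fields along an antiholomorphic sphere}

We now study the system that arises in the limit.
For a function or a section \(f\) on \(\C\), we write \(f=\mathcal O(\nu)\) if the quadratic mean of \(f\) on \(\D_R\setminus\D_{R/2}\) is \(O(R^\nu)\) as \(R\to\infty\).

\begin{propo}\label{liouville}
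Let \(U\colon\widehat\C\to N\) be an antiholomorphic diffeomorphism and let \(k>0\).
Let \(Y\), \(X\) and \(G\) be sections of \(U^*TN\) of class \(W^{1,2}_\loc(\C)\) such that
\begin{equation}\label{limitSystem}
 \nabla_\zeta Y=0,\qquad
 \nabla_{\bar\zeta}X=kY,\qquad
 \nabla_{\bar\zeta}G=\tfrac12\kappa(U)\herm bY\,X .
\end{equation}
If \(Y=\mathcal O(-\frac34)\), \(X=\mathcal O(\frac14)\) and \(G=\mathcal O(-\frac14)\), then \(Y=0\).
\end{propo}

\begin{proof}
The sections are smooth by elliptic regularity.
We write \(Y=ab\).
Since \(\nabla_\zeta b=0\), the function \(a\) is antiholomorphic on \(\C\), and \(a=\mathcal O(\frac54)\) by \eqref{gauss}.
Hence \(a=a_0+a_1\bar\zeta\) with \(a_0,a_1\in\C\).

We set \(p=\herm Xb\), \(q=\herm Gb\) and \(\Gamma=\partial_\zeta\log e\).
Then \(p=\mathcal O(-\frac74)\) and \(q=\mathcal O(-\frac94)\).
By \eqref{leibniz}, \eqref{gauss} and \eqref{limitSystem},
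\begin{equation}\label{scalarSystem}
 \partial_{\bar\zeta}p=k\,a\,e
 \qquad\text{and}\qquad
 \partial_{\bar\zeta}q=\tfrac12\kappa(U)\,\bar a\,e\,p=-\bar a\,p\,\partial_{\bar\zeta}\Gamma .
\end{equation}
Let \(\chi\in C^\infty(\R)\) be equal to \(1\) on \((-\infty,1/2]\) and to \(0\) on \([1,+\infty)\), and let \(\chi_R(\zeta)=\chi(\abs\zeta/R)\).
If \(f\) is smooth and \(f=\mathcal O(\nu)\) with \(\nu<-1\), an integration by parts gives
\begin{equation}\label{noFlux}
 \lim_{R\to\infty}\int_\C\chi_R\,\partial_{\bar\zeta}f=0 .
\end{equation}
Applying this to \(p\), we obtain \(\int_\C a\,e=0\).
If \(a_1=0\), it follows that \(a_0=0\) and \(Y=0\).

It remains to exclude \(a_1\ne0\).
In this case, after a translation of \(\zeta\), which does not affect the assumptions, \(a=a_1\bar\zeta\).
We consider the function
\[
 f=\zeta q+\bar a_1\,(\zeta^2\Gamma+2\zeta)\,p .
\]
By \eqref{gauss}, \(\zeta^2\Gamma+2\zeta\) is bounded at infinity, so that \(f=\mathcal O(-\frac54)\).
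When we compute \(\partial_{\bar\zeta}f\) with \eqref{scalarSystem}, the two terms that contain \(\partial_{\bar\zeta}\Gamma\) cancel and we are left with
\[
 \partial_{\bar\zeta}f=k\abs{a_1}^2\,\bar\zeta\,(\zeta^2\partial_\zeta e+2\zeta e)
 =k\abs{a_1}^2\,\partial_\zeta\bigl(\zeta^2\bar\zeta\,e\bigr).
\]
On the other hand, by \eqref{gauss},
\[
 \int_\C\chi_R\,\partial_\zeta\bigl(\zeta^2\bar\zeta\,e\bigr)
 =-\frac1{2R}\int_\C\abs\zeta^3\,e(\zeta)\,\chi'\Bigl(\frac{\abs\zeta}R\Bigr)
 \xrightarrow[R\to\infty]{}\pi\,\tilde e(0)>0 .
\]
This contradicts \eqref{noFlux}.
\end{proof}

\subsection{Asymptotics of the tension field}

We are now in a position to prove the obstruction.

\begin{proof}[Proof of proposition~\ref{obstruction}]
We assume that \(\alpha_u(0)\ne0\), and we work with the subsequence given by lemma~\ref{structure}.
We set
\[
 \Lambda_j=\norm{\tau_j}_{-3/4},\qquad c_j=\Lambda_j\delta_j^{1/4},\qquad\gamma_j=\nabla_z\tau_j .
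\]
The \(L^2\) bounds imply that
\begin{equation}\label{trivialBounds}
 [\tau_j]+[L_j\tau_j]\le C\,\omega_j^{-1},
\end{equation}
and in particular that \(c_j\le C\).
By \eqref{jacobi},
\begin{equation}\label{equationGamma}
 \nabla_{\bar z}\gamma_j=\tfrac{\rho_j}4L_j\tau_j
 +\tfrac{\kappa(u_j)}2\bigl(\herm{\beta_j}{\tau_j}-\herm{\tau_j}{\alpha_j}\bigr)\alpha_j .
\end{equation}
By lemma~\ref{structure}~\eqref{outer}, the sections \(\alpha_j\), \(\tau_j\) and \(\gamma_j\) are bounded in \(L^2(\mathcal A)\).

\medbreak
\emph{We first show that the tension field is large.}
By \eqref{firstOrder} and by \eqref{estimateZbar} with \(\nu=1/4\),
\[
 \norm{\alpha_j}_{1/4}\le C(\Lambda_j+1).
\]
If \(\Lambda_j\) were bounded along a subsequence, the quadratic mean of \(\alpha_u\) on \(\D_{\abs z/4}(z)\) would be at most \(C\abs z^{1/4}\) for every \(z\in\D_1\setminus\{0\}\), and thus \(\alpha_u(0)=0\).
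Hence \(\Lambda_j\to+\infty\).

In view of lemma~\ref{structure}~\eqref{pointwise}, we can apply lemma~\ref{interior} on the disks \(\D_{\omega_j(z)/4}(z)\), after a dilation.
It gives \(\abs{\tau_j}\le C([\tau_j]+\omega_j^2[L_j\tau_j])\) in \(\overline\D_1\).
Together with \eqref{trivialBounds} and lemma~\ref{structure}~\eqref{outer}, we obtain
\begin{equation}\label{boundsTauAlpha}
 \abs{\tau_j}\le C\Lambda_j\,\omega_j^{-3/4}\quad\text{in }\D_{4/3}
 \qquad\text{and}\qquad
 \norm{\alpha_j}_{1/4}\le C\Lambda_j .
\end{equation}

\medbreak
\emph{Next we show that \(\Lambda_j\) is attained, up to a constant, at the scale of the bubble.}
By \eqref{equationGamma}, \eqref{trivialBounds} and lemma~\ref{structure}~\eqref{pointwise},
\[
 \norm{\nabla_{\bar z}\gamma_j}_{-11/4}
 \le C+C\sup_{\D_{4/3}}\bigl(\omega_j^{3/4}\abs{\tau_j}\bigr)\bigl(\omega_j\abs{\alpha_j}\bigr).
\]
Given \(\eta>0\), there is \(r>0\) such that \(\omega_j\abs{\alpha_j}\le\eta\) in \(\D_r\) for large \(j\).
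The supremum over \(\D_r\) is then at most \(C\eta\Lambda_j\) by \eqref{boundsTauAlpha}, while the supremum over \(\D_{4/3}\setminus\D_r\) is bounded independently of \(j\).
Hence \(\norm{\nabla_{\bar z}\gamma_j}_{-11/4}=o(\Lambda_j)\), and \eqref{estimateZbar} with \(\nu=-7/4\) gives \(\norm{\gamma_j}_{-7/4}=o(\Lambda_j)\).
By \eqref{estimateZ} with \(\nu=-3/4\),
\[
 \Lambda_j\le o(\Lambda_j)+C\,\delta_j^{-1/4}\norm{\tau_j}_{L^2(\D_{\delta_j})} .
\]
For large \(j\), we have therefore
\begin{equation}\label{nontrivial}
 \norm{\tau_j}_{L^2(\D_{\delta_j})}\ge c_j/C .
\end{equation}

\medbreak
\emph{We then estimate \(\gamma_j\) quadratically.}
By \eqref{equationGamma}, \eqref{trivialBounds}, \eqref{boundsTauAlpha} and the bound \(\abs{Du_j}\le C/\omega_j\),
\[
 \omega_j^{5/4}\,[\nabla_{\bar z}\gamma_j]
 \le C\omega_j^{1/4}+C\Lambda_j^2\,\omega_j^{\frac54-\frac34+\frac14-1}
 \le C\Lambda_j^2\,\delta_j^{-1/4}.
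\]
By \eqref{estimateZbar} with \(\nu=-1/4\), we have \(\norm{\gamma_j}_{-1/4}\le C\Lambda_j^2\delta_j^{-1/4}\), that is,
\begin{equation}\label{boundGamma}
 [\gamma_j]\le C\,\frac{c_j^2}{\delta_j}\Bigl(\frac{\omega_j}{\delta_j}\Bigr)^{-1/4}.
\end{equation}

\medbreak
\emph{Finally we pass to the limit.}
We define sections along \(U_j=u_j(\delta_j\,\cdot)\) by
\[
 Y_j=\frac{\delta_j}{c_j}\,\tau_j(\delta_j\,\cdot),\qquad
 X_j=\frac1{c_j}\,\alpha_j(\delta_j\,\cdot),\qquad
 G_j=\frac{\delta_j}{c_j^2}\,\gamma_j(\delta_j\,\cdot).
\]
By \eqref{boundsTauAlpha} and \eqref{boundGamma}, for \(\abs\zeta\le1/\delta_j\) we have \(\abs{Y_j(\zeta)}\le C(1+\abs\zeta)^{-3/4}\), and the quadratic means of \(X_j\) and \(G_j\) on \(\D_{(1+\abs\zeta)/4}(\zeta)\) are at most \(C(1+\abs\zeta)^{1/4}\) and \(C(1+\abs\zeta)^{-1/4}\) respectively.
By \eqref{nontrivial}, \(\norm{Y_j}_{L^2(\D_1)}\ge1/C\).
The definition of \(\gamma_j\) and the equations \eqref{firstOrder} and \eqref{equationGamma} become
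\begin{align*}
 \nabla_\zeta Y_j&=\delta_jc_j\,G_j,\\
 \nabla_{\bar\zeta}X_j&=\tfrac14\rho_j(\delta_j\,\cdot)\,Y_j,\\
 \nabla_{\bar\zeta}G_j&=H_j+\tfrac12\kappa(U_j)\bigl(\herm{\beta_{U_j}}{Y_j}-\herm{Y_j}{\alpha_{U_j}}\bigr)X_j,
\end{align*}
where \(H_j=\frac{\delta_j^2}{4c_j^2}(\rho_jL_j\tau_j)(\delta_j\,\cdot)\).
We have \(\delta_jc_j\to0\) and
\[
 \norm{H_j}_{L^2(\D_{1/\delta_j})}\le C\,\frac{\delta_j}{c_j^2}=C\,\frac{\delta_j^{1/2}}{\Lambda_j^2}\to0 .
\]
The three right-hand sides are bounded in \(L^2_\loc(\C)\).
Up to a subsequence, \(Y_j\), \(X_j\) and \(G_j\) thus converge strongly in \(L^2_\loc(\C)\) and weakly in \(W^{1,2}_\loc(\C)\) to sections \(Y\), \(X\) and \(G\) along \(U\).
Since \(\alpha_{U_j}\to0\) and \(\beta_{U_j}\to b\) locally uniformly, these sections satisfy the assumptions of proposition~\ref{liouville} with \(k=\rho(0)/4\).
Hence \(Y=0\), whereas \(\norm Y_{L^2(\D_1)}\ge1/C\).
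\end{proof}

\section{Singular solutions of the flow}

\subsection{Lifespan of concentrating initial data}

In this part and in the next one, \((M,g)\) is a closed surface and \(N\) is diffeomorphic to \(\mathbb S^2\) or to \(\R P^2\).
We denote by \(\widetilde N\) the Riemannian universal covering of \(N\), with a fixed orientation.
A \emph{conformal chart} is a smooth embedding \(\varphi\colon\overline\D_2\to M\) such that \(\varphi^*g=\rho\abs{dz}^2\).
Maps from a disk to \(N\), and homotopies of such maps, lift to \(\widetilde N\).
Since the covering is a local isometry, the previous section applies to these lifts, which we do not distinguish in the notation.

\begin{propo}\label{lifespan}
Let \(\varphi\) be a conformal chart, let \((r_j)_{j\in\mathbb N}\) be a sequence in \((0,1]\) that converges in \([0,1]\), and let \((v_j)_{j\in\mathbb N}\) be a sequence in \(C^\infty(M,N)\) such that
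\[
 \sup_{j\in\mathbb N}E_1(v_j)<+\infty
 \qquad\text{and}\qquad
 \lim_{j\to\infty}r_j^2E_2(v_j)=0 .
\]
If the maps \(v_j\circ\varphi(r_j\,\cdot)\) concentrate an antiholomorphic sphere on a map \(w\) such that \(\alpha_w(0)\ne0\), then
\[
 \lim_{j\to\infty}\frac{T(v_j)}{r_j^4}=0 .
\]
\end{propo}

\begin{proof}
We assume that there is \(\theta>0\) such that \(T(v_j)>\theta r_j^4\) along a subsequence.
Let \(u_j(t)\) be the value at the time \(r_j^4t\) of the solution that starts from \(v_j\).
Then \(u_j\) solves \eqref{flow} on \([0,\theta]\) for the metric \(g_j=r_j^{-2}g\) and the parameter \(\lambda r_j^2\).
For this metric, the Dirichlet energy of \(v_j\) is unchanged and its bienergy is \(r_j^2E_2(v_j)\).
By lemma~\ref{energy}, whose constant does not depend on the metric, the Dirichlet energy of \(u_j(t)\) is bounded and, all quantities being computed with \(g_j\),
\begin{equation}\label{dissipation}
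 \sup_{t\in[0,\theta]}\int_M\abs{\tau(u_j(t))}^2
 +\int_0^\theta\!\!\int_M\bigl(\abs{L_{u_j}\tau(u_j)}^2+\abs{\partial_tu_j}^2\bigr)\to0 .
\end{equation}
In particular, there are times \(t_j\in[0,\theta]\) at which \(\int_M\abs{L_{u_j}\tau(u_j)}^2\to0\).

We set \(w_j(t)=u_j(t)\circ\varphi(r_j\,\cdot)\).
In this chart, the metric \(g_j\) is \(\rho(r_jz)\abs{dz}^2\), and the conformal factors converge uniformly to a function that is bounded from above and from below by positive constants.
By \eqref{dissipation}, \(w_j(t_j)-w_j(0)\to0\) in \(L^2(\D_2)\).
If \(\chi\in C_c^\infty(\D_2)\), an integration by parts gives
\[
 \frac d{dt}\int_{\D_2}\chi\abs{\alpha_{w_j}}^2
 =2\operatorname{Re}\int_{\D_2}\chi\herm{\nabla_z\partial_tw_j}{\alpha_{w_j}}
 =-2\operatorname{Re}\int_{\D_2}\herm{\partial_tw_j}{\nabla_{\bar z}(\chi\alpha_{w_j})} .
\]
By \eqref{firstOrder}, the absolute value of the right-hand side is at most
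\[
 C_\chi\norm{\partial_tw_j}_{L^2}\bigl(\norm{\tau(w_j)}_{L^2}+\norm{Dw_j}_{L^2}\bigr),
\]
whose integral over \([0,\theta]\) tends to \(0\) by \eqref{dissipation}.
The same computation applies to \(\beta_{w_j}\).

Since the energies are bounded, it follows that the sequence \((w_j(t_j))_{j\in\mathbb N}\) still concentrates an antiholomorphic sphere on \(w\).
Proposition~\ref{obstruction} gives \(\alpha_w(0)=0\), which is a contradiction.
\end{proof}

\subsection{Construction of initial data}

We can now state the precise form of proposition~\ref{introBlowup}.

\begin{propo}\label{blowup}
Let \(\lambda\in\R\), let \(v_0\in C^\infty(M,N)\), let \(\Omega\subseteq M\) be open and nonempty and let \(\varepsilon>0\).
There is a map \(v\in C^\infty(M,N)\), homotopic to \(v_0\) and equal to \(v_0\) outside \(\Omega\), such that
\[
 E_1(v)\le E_1(v_0)+2\abs{\widetilde N}+\varepsilon,
 \qquad
 E_2(v)\le E_2(v_0)+\varepsilon,
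\]
and such that \(T(w)<\varepsilon\) for every smooth map \(w\) in some neighborhood of \(v\) in \(W^{2,2}(M,N)\).
\end{propo}

The map \(v\) is obtained by inserting a small holomorphic sphere in \(v_0\), and then a much smaller antiholomorphic sphere in the first one.
The next lemma shows that each insertion has an arbitrarily small cost in bienergy.

\begin{lemma}\label{insertion}
Let \(w\in C^\infty(\overline\D_2,\widetilde N)\).
There is a sequence \((w_k)_{k}\) of smooth maps that concentrates an antiholomorphic sphere on \(w\) and such that
\begin{enumerate}[(i)]
\item \(w_k=w\) outside \(\D_{e^{-k}}\),
\item \(\tau(w_k)\to\tau(w)\) in \(L^2(\D_2)\),
\item\label{exactBubble} there are positive numbers \(r_k\to0\) and an antiholomorphic diffeomorphism \(\Psi\colon\widehat\C\to\widetilde N\) such that \(w_k(r_k\,\cdot)=\Psi\) in \(\D_2\).
\end{enumerate}
The same statement holds with ``holomorphic'' in place of ``antiholomorphic''.
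\end{lemma}

\begin{proof}
By the uniformization theorem, there is a holomorphic diffeomorphism \(\Phi\colon\widehat\C\to\widetilde N\) with \(\Phi(0)=w(0)\).
Near the origin, \(w=\Phi\circ f\), where \(f\) is a smooth complex function and \(f(0)=0\).
Let \(\eta\in C^\infty(\R)\) be equal to \(1\) on \((-\infty,1]\) and to \(0\) on \([2,+\infty)\).
For large \(k\), we set \(s_k=e^{-2k}\) and
\[
 f_k(z)=\eta\Bigl(\frac1k\log\frac1{\abs z}\Bigr)f(z).
\]
Then \(f_k=f\) for \(\abs z\ge e^{-k}\) and \(f_k=0\) in \(\D_{s_k}\).
Since \(\abs{f(z)}\le C\abs z\), we have \(\abs{Df_k}\le C\) and \(\abs{D^2f_k(z)}\le C+C/(k\abs z)\).
Hence
\[
 \int_{\D_{e^{-k}}}\bigl(\abs{Df_k}^2+\abs{Df_k}^4+\abs{D^2f_k}^2\bigr)
 \le Ce^{-2k}+\frac C{k^2}\log\frac{e^{-k}}{s_k}\to0 .
\]
The energy and the bienergy of \(\Phi\circ f_k\) in \(\D_{e^{-k}}\) thus tend to \(0\).

For \(r>0\), we define a smooth map in \(\D_{e^{-k}}\) by
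\[
 w_{k,r}(z)=\Phi\Bigl(f_k(z)+\eta\Bigl(\frac{4\abs z}{s_k}\Bigr)\frac r{\bar z}\Bigr),
\]
and we extend it by \(w\).
In \(\D_{s_k/4}\), this map is \(\Phi(r/\bar z)\): it is antiholomorphic, its tension field vanishes, and its energy tends to \(\abs{\widetilde N}\) as \(r\to0\).
In \(\D_{e^{-k}}\setminus\D_{s_k/4}\), it converges to \(\Phi\circ f_k\) in \(C^2\) as \(r\to0\).
It suffices to take \(w_k=w_{k,r_k}\) with \(r_k\le s_k/8\) small enough, and \(\Psi(z)=\Phi(1/\bar z)\).
For the holomorphic version, we replace \(\bar z\) by \(z\).
\end{proof}

\begin{proof}[Proof of proposition~\ref{blowup}]
We fix a conformal chart \(\varphi\) with values in \(\Omega\).
The holomorphic version of lemma~\ref{insertion}, applied in this chart, gives smooth maps \(v_j^+\colon M\to N\), radii \(r_j\to0\) and a holomorphic diffeomorphism \(\Psi\) such that
\[
 v_j^+\circ\varphi(r_j\,\cdot)=\Psi\quad\text{in }\D_2,\qquad
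 E_1(v_j^+)\to E_1(v_0)+\abs{\widetilde N},\qquad
 E_2(v_j^+)\to E_2(v_0).
\]
In particular \(\alpha_\Psi(0)\ne0\).

For each fixed \(j\), we apply the antiholomorphic version of lemma~\ref{insertion} to \(v_j^+\circ\varphi\).
After the dilation by \(r_j\), the resulting sequence concentrates an antiholomorphic sphere on \(\Psi\).
Choosing a sufficiently advanced term for each \(j\), we obtain maps \(v_j\in C^\infty(M,N)\), equal to \(v_0\) outside \(\varphi(\D_1)\), such that the maps \(v_j\circ\varphi(r_j\,\cdot)\) concentrate an antiholomorphic sphere on \(\Psi\),
\[
 E_1(v_j)\to E_1(v_0)+2\abs{\widetilde N},\qquad E_2(v_j)\to E_2(v_0),
\]
and the integral of the Jacobian of \(v_j\circ\varphi\) over \(\D_2\) converges to that of \(v_0\circ\varphi\).
The difference of these two integrals is \(\abs{\widetilde N}\) times the degree of the sphere obtained by gluing both maps along \(\partial\D_2\).
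This degree vanishes for large \(j\), and then \(v_j\) is homotopic to \(v_0\).

We claim that for every large \(j\), we have \(T<\varepsilon\) in a neighborhood of \(v_j\) in \(W^{2,2}(M,N)\).
Otherwise, along a subsequence, there are smooth maps \(w_j\) with \(T(w_j)\ge\varepsilon\) that are as close to \(v_j\) in \(W^{2,2}\) as we wish.
On a surface, convergence in \(W^{2,2}\) implies uniform convergence and convergence in \(W^{1,4}\), and thus convergence in \(L^2\) of the tension fields.
We can therefore choose \(w_j\) so that \(E_1(w_j)\) and \(E_2(w_j)\) are bounded and the maps \(w_j\circ\varphi(r_j\,\cdot)\) concentrate an antiholomorphic sphere on \(\Psi\).
Since \(r_j\to0\), proposition~\ref{lifespan} gives \(T(w_j)\to0\), which is a contradiction.
We conclude by taking \(v=v_j\) with \(j\) large.
\end{proof}

\subsection{Problem of global smoothness}

We first settle the case in which both manifolds are surfaces.

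\begin{propo}\label{dichotomy}
Let \(M\) and \(N\) be closed connected Riemannian surfaces and let \(\lambda\in\R\).
The following statements are equivalent.
\begin{enumerate}[(i)]
\item\label{global} For every \(v\in C^\infty(M,N)\), \(T(v)=+\infty\),
\item\label{infinite} the group \(\pi_1(N)\) is infinite,
\item\label{noSphere} every harmonic map from \(\widehat\C\) to \(N\) is constant.
\end{enumerate}
\end{propo}

\begin{proof}
If \(\pi_1(N)\) is finite, then \(N\) is diffeomorphic to \(\mathbb S^2\) or to \(\R P^2\), and proposition~\ref{blowup} applies.
Hence \eqref{global} implies \eqref{infinite}.

If \(\pi_1(N)\) is infinite, the universal covering of \(N\) is conformally a plane or a disk.
A harmonic map from \(\widehat\C\) to \(N\) lifts to a harmonic map into this covering.
The lift is holomorphic or antiholomorphic, because its Hopf differential vanishes \cite{el}, and it is constant by the maximum principle.
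Hence \eqref{infinite} implies \eqref{noSphere}.

Finally, \eqref{noSphere} implies \eqref{global} by proposition~\ref{continuation}.
\end{proof}

The singular solutions can be transported to higher dimensions, in particular to the other subcritical dimension three.
We make no stability claim in this setting.

\begin{propo}\label{allDimensions}
Let \(\Sigma\) be a closed Riemannian surface, let \(M'\) be a closed Riemannian manifold, possibly reduced to a point, and let \(M=\Sigma\times M'\).
Assume that there is a totally geodesic isometric immersion \(\iota\) of a Riemannian two-dimensional sphere \(S\) into the closed manifold \(N\).
Then for every \(\lambda\in\R\) and every \(\varepsilon>0\), there is \(v\in C^\infty(M,N)\) such that \(E_2(v)<\varepsilon\) and \(T(v)<\varepsilon\).
\end{propo}

\begin{proof}
Proposition~\ref{blowup}, applied to a constant map, gives a solution \(u\) from \(\Sigma\) to \(S\) whose initial bienergy and lifespan are as small as we wish.
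Let \(\pi\colon M\to\Sigma\) be the projection.
Since \(\iota\) is totally geodesic, \(\iota\circ u\circ\pi\) solves \eqref{flow}, and it is the solution that starts from \(v=\iota\circ u(0)\circ\pi\) by uniqueness.
The bienergy of \(v\) is that of \(u(0)\) multiplied by the volume of \(M'\).
By proposition~\ref{continuation}, the derivative of \(\iota\circ u\circ\pi\) is unbounded, so that this solution cannot be continued beyond the lifespan of \(u\).
\end{proof}

For a target of dimension at least three, proposition~\ref{continuation} still shows that the absence of harmonic spheres is sufficient for global smoothness on surfaces.
Our proof of the converse relies on the target being two-dimensional, through the identity \eqref{jacobi}.

\begin{open}
Let \(M\) be a closed surface and let \(N\) be a closed manifold of dimension at least three that carries a nonconstant harmonic sphere.
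Is there always a map \(v\in C^\infty(M,N)\) such that \(T(v)<+\infty\)?
\end{open}

\end{document}
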